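\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{construction}[thm]{Construction}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ker}{Ker}
\newcommand{\calt}{\mathcal{T}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\RR}{\mathbb{R}}

\title{Graphs of lattices, aspherical manifolds and the Hopf property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a closed aspherical manifold whose fundamental group is not Hopfian, and a compact non-positively curved square complex with the same property. The square complex is obtained from a commensurated subgroup of an irreducible lattice in a product of two trees. The manifold is built from the square complex by a variant of the reflection group trick. We also show that torsion-free uniform lattices in a product of two trees are themselves Hopfian.
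\end{abstract}
\maketitle

\section{Introduction}

A group is \emph{Hopfian} if each of its surjective endomorphisms is injective, and \emph{non-Hopfian} otherwise. A space is \emph{aspherical} if it is connected and its universal cover is contractible. A group is \emph{cocompactly cubulated} if it acts properly and cocompactly on a $\CAT(0)$ cube complex. This paper concerns two basic questions:
\begin{enumerate}[label=(Q\arabic*)]
\item Is the fundamental group of every closed aspherical manifold Hopfian?\label{q1}
\item Is every cocompactly cubulated group Hopfian?\label{q2}
\end{enumerate}
The first arises from Hopf's problem of whether a degree one self-map of a closed manifold must be a homotopy equivalence, see \cite[Problem~5.26]{Kir} and \cite{Hau,Neo}. Such a map is surjective on fundamental groups, so a positive answer to \ref{q1} would solve Hopf's problem for all aspherical manifolds.

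For the classical examples both answers are positive. Finitely generated residually finite groups are Hopfian by a theorem of Mal'cev. This covers locally symmetric spaces, manifolds of dimension at most three, and virtually special cube complexes \cite{HW}. Torsion-free hyperbolic groups are Hopfian by Sela \cite{Sel}.

Residual finiteness is known to fail in both settings. Mess \cite{Mes} showed this for aspherical manifolds using Davis' reflection group trick, and Wise \cite{Wis07} and Burger--Mozes \cite{BM} showed it for square complexes. There are also non-Hopfian $\CAT(0)$ groups, due to Wise \cite{Wis96} and Leary--Minasyan \cite{LM}. These results do not answer either question. The reflection group trick realises a non-Hopfian group as a retract of a manifold group, but it does not extend the endomorphism. The $\CAT(0)$ examples rely on Euclidean planes glued along directions which are neither parallel nor orthogonal. To our knowledge both questions were open, and we answer both in the negative.

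\begin{thmx}\label{thm.A}
There exist a closed aspherical manifold $Z$ of dimension $133$ and a compact non-positively curved square complex $K$ such that each of $\pi_1Z$ and $\pi_1K$ is a quotient of the other. The group $\pi_1Z$ is non-Hopfian. Consequently, in every dimension $n\geq133$ there is a closed aspherical manifold with non-Hopfian fundamental group.
\end{thmx}

\begin{thmx}\label{thm.B}
The group $\Lambda$ with generators $a,b,x,y,s,t$ and relations
\[axbx=ayb^{-1}y=ax^{-1}ay^{-1}=bybx^{-1}=1,\qquad sas^{-1}=tbt^{-1}=y^3\]
is non-Hopfian. It is the fundamental group of a non-positively curved complex made of $18$ squares.
\end{thmx}

Our starting point is the approach of Hughes \cite{Hug}, who studies a lattice in a product with a tree factor through its commensurated subgroups. Such a lattice is a graph of commensurable lattices, and its irreducibility is detected by the failure of the vertex groups to be separable. In Section~\ref{sec.square} we exhibit an extreme form of this failure. A lattice $\Gamma$ of Stix and Vdovina \cite{SV} has an endomorphism which stretches both trees by a factor of three, and yet its image and one vertex lattice generate $\Gamma$. Following Baumslag--Solitar \cite{BS} and Wise \cite{Wis96}, we adjoin stable letters which extract roots. Only the vertex lattice has to be recovered in this way, so all gluings can be made along the factor directions. This gives Theorem~\ref{thm.B}. The stable letters are needed, since torsion-free uniform lattices in a product of two trees are Hopfian (Proposition~\ref{prop.hopfian}).

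In Section~\ref{sec.absorb} we adapt an idea of Meier \cite{Mei} and Baumslag--Miller \cite{BaM}. For a large class of groups $A$, which we call \emph{absorbable}, there is a free product $M$ of copies of $\Lambda$ and $\mathbb Z$ which surjects onto $M\times A$. The simple lattices of Burger and Mozes supply examples.

In Section~\ref{sec.fill} we close up a manifold with corners by attaching other manifolds along its facets. The untwisted version of this construction is a generalised polyhedral product as in \cite{Dav12}. In Section~\ref{sec.manifold} we apply it twice. The first application produces a manifold with absorbable fundamental group $A$. The second produces $Z$, together with a retraction of $\pi_1Z$ onto a free product of copies of $M$ and $\mathbb Z$. Each copy of $A$ killed by the retraction commutes with a copy of $M$, which can therefore regenerate it.

The resulting self-map of $Z$ has degree zero, so Theorem~\ref{thm.A} does not settle Hopf's problem for degree one maps. We return to this in Section~\ref{sec.questions}.

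\section{Preliminaries}

Here we collect the results that we use from the literature. Section~\ref{sec.pre.lat} treats lattices and Section~\ref{sec.pre.facet} treats the reflection group trick.

\subsection{Lattices in a product of two trees}\label{sec.pre.lat}
Let $\calt_1$ and $\calt_2$ be locally finite leafless trees with infinitely many ends. After subdividing, we may assume that lattices act on them without inversions. A subgroup is \emph{commensurated} if it is commensurable with each of its conjugates. We need the following case of Hughes' structure theorem.

\begin{thm}[{\cite[Theorem~A]{Hug}}]\label{thm.structure}
A torsion-free uniform lattice $\Gamma<\Aut(\calt_1)\times\Aut(\calt_2)$ splits as a finite graph of groups with Bass--Serre tree $\calt_1$. The local groups are commensurated in $\Gamma$ and are uniform lattices in $\Aut(\calt_2)$. In particular, they are free of finite rank.
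\end{thm}

The next result is used only in Proposition~\ref{prop.hopfian}. An action on a tree is \emph{non-elementary} if it preserves no non-empty finite set of vertices or ends.

\begin{thm}[{\cite[Theorem~1.5]{MS}}]\label{thm.MS}
Let $G_1$ and $G_2$ be locally compact $\sigma$-compact groups and let $\Gamma<G_1\times G_2$ be a lattice with dense projections. If $\Gamma$ acts non-elementarily on a simplicial tree, then on some invariant subtree the action extends to a continuous action of $G_1\times G_2$ which factors through $G_1$ or $G_2$.
\end{thm}

\subsection{Manifolds with facets}\label{sec.pre.facet}
A \emph{manifold with facets} is a compact connected PL $n$-manifold $X$ with a finite family $(F_i)_{i\in I}$ of non-empty closed subsets covering $\partial X$, called \emph{facets}. We require that each point has a neighbourhood $\RR^{n-k}\times[0,\infty)^k$ which meets exactly $k$ facets, and meets them in its $k$ boundary hyperplanes. Facets may be disconnected. Define
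\[D(X)=\{(x,(t_i))\in X\times[0,1]^I : t_i\in\{0,1\}\text{ whenever }x\notin F_i\}.\]
This is the closed manifold obtained by reflecting $X$ in all of its facets, with a collar inserted along each. We say $X$ is \emph{reflective} if $D(X)$ is aspherical.

A \emph{lifted facet} is a component of the preimage of a facet in the universal cover $\widetilde X$. We will use the following condition.
\begin{enumerate}[(F)]
\item Every non-empty finite family of pairwise intersecting lifted facets has non-empty contractible intersection.
\end{enumerate}

\begin{thm}[{Davis \cite{Dav83}, \cite[Chapters~8, 9 and \S11.1]{Dav08}}]\label{thm.davis}
An aspherical manifold with facets which satisfies \textup{(F)} is reflective.
\end{thm}

Condition (F) is arranged by the usual subdivision into dual cells. Let $N$ be an $n$-manifold with facets $R,P_1,\dots,P_r$, where $r\geq0$. Triangulate $R$ so that each $R\cap P_j$ is a subcomplex. For a simplex $\tau$, let $C_\tau$ be the closed star of its barycentre in the second barycentric subdivision of $R$. The cells $C_\tau$ are contractible, and two of them meet exactly when one simplex is a face of the other. Let $R_q$ be the disjoint union of the $C_\tau$ with $\dim\tau=q$. Then $N$ is a manifold with facets $R_0,\dots,R_{n-1},P_1,\dots,P_r$, and we say that we have \emph{subdivided} $R$.

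\begin{lemma}\label{lem.subdivide}
If \textup{(F)} holds for families of lifted facets lying over $P_1,\dots,P_r$, then \textup{(F)} holds after subdividing $R$.
\end{lemma}
\begin{proof}
Lift the triangulation to the preimage $\widetilde R$ of $R$. Consider a pairwise intersecting family consisting of cells $C_{\tau_1},\dots,C_{\tau_k}$, with $k\geq1$, and some lifted facets $\widetilde P_j$. The simplices $\tau_i$ are pairwise comparable, so they span a simplex $\delta$ of the barycentric subdivision. A cell $C_\tau$ meets a subcomplex only if $\tau$ lies in it. Hence every $\tau_i$ lies in $L=\widetilde R\cap\bigcap_j\widetilde P_j$. The intersection of the family is the dual cone of $\delta$ in the barycentric subdivision of $L$, which is contractible.
\end{proof}

Finally, every finite connected $2$-complex is homotopy equivalent to a compact orientable $4$-manifold $N$ built from handles of index at most two. We call $N$ a \emph{thickening}. Reversing the handle decomposition shows that $\partial N$ is connected and that $\pi_1\partial N\to\pi_1N$ is surjective.

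\section{A non-Hopfian square complex}\label{sec.square}

In Section~\ref{sec.lattice} we describe the lattice and its endomorphism. In Section~\ref{sec.roots} we prove Theorem~\ref{thm.B}, and in Section~\ref{sec.hopfian} we show that lattices are Hopfian. Throughout, $\bar g$ denotes $g^{-1}$.

\subsection{An expanding endomorphism}\label{sec.lattice}
Let
\[\Gamma=\langle a,b,x,y\mid axbx,\ ay\bar by,\ a\bar xa\bar y,\ byb\bar x\rangle.\]
The relations are equivalent to the following table, whose entry in row $h$ and column $v$ equals $hv$.
\[
\begin{array}{c|cccc}
 & x & \bar x & y & \bar y\\ \hline
a & \bar x\bar b & y\bar a & \bar yb & x\bar a\\
\bar a & \bar ya & xb & \bar xa & y\bar b\\
b & \bar x\bar a & \bar y\bar b & x\bar b & ya\\
\bar b & yb & xa & \bar y\bar a & \bar xb
\end{array}
\]
Each of the sixteen pairs $hv$ occurs at exactly one corner of the four squares. So the link of the vertex in the presentation complex is $K_{4,4}$, and the universal cover is a product of two $4$-regular trees. Thus $\Gamma$ is a torsion-free uniform lattice. Its vertex lattices $\langle a,b\rangle$ and $\langle x,y\rangle$ are free of rank two and intersect trivially.

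\begin{prop}\label{prop.frob}
The assignment $a\mapsto b^3$, $b\mapsto a^3$, $x\mapsto\bar x^3$, $y\mapsto y^3$ defines an endomorphism $\varphi$ of $\Gamma$. Moreover, $\Gamma$ is generated by $\varphi(\Gamma)$ and the vertex lattice $\langle a,b\rangle$.
\end{prop}
\begin{proof}
Using the table three times moves a letter $h\in\{a,b\}$ past a word of length three in $x$ and $y$. In this way one checks that in each row below $hv_i=v_{i+1}h'$ for $i=0,1,2$.
\[
\begin{array}{cc|cccc}
h & h' & v_0 & v_1 & v_2 & v_3\\ \hline
b & \bar a & \bar x^3 & \bar yxy & y\bar x\bar y & x^3\\
b & a & y^3 & x\bar y\bar x & \bar xyx & \bar y^3\\
b & \bar b & x^3 & \bar x\bar y\bar x & \bar y\bar x\bar y & y^3\\
a & \bar a & y^3 & \bar yx\bar y & x\bar yx & \bar x^3
\end{array}
\]
Therefore $h^3v_0=v_3h'^3$ in each row, that is,
\[b^3\bar x^3=x^3\bar a^3,\qquad b^3y^3=\bar y^3a^3,\qquad b^3x^3=y^3\bar b^3,\qquad a^3y^3=\bar x^3\bar a^3.\]
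These say that the images of the four relators are trivial, so $\varphi$ is well defined.

The first and last rows give $b\bar x^3a=\bar yxy$ and $ay^3a=\bar yx\bar y$. Hence
\begin{equation}\label{eq.y2}
(ay^3a)^{-1}(b\bar x^3a)=y^2.
\end{equation}
So $\langle a,b,x^3,y^3\rangle$ contains $y^2$, and hence $y$. It contains $\bar yxy$, and hence $x$.
\end{proof}

\begin{remark}
The group $\Gamma$ is a quaternionic lattice over a function field of characteristic three \cite{SV}. Up to a symmetry of the presentation, $\varphi$ is induced by the Frobenius map. For other self-similarity phenomena in lattices in products of trees, see \cite{CV}.
\end{remark}

\subsection{Extracting roots}\label{sec.roots}
The group $\Lambda$ is the HNN extension of $\Gamma$ with stable letters $s,t$ and relations $sa\bar s=y^3$ and $tb\bar t=y^3$.

\begin{proof}[Proof of Theorem~\ref{thm.B}]
We first build the complex. In the presentation complex of $\Gamma$, subdivide the edges $a$ and $b$ into three, and accordingly each square into three squares. Attach two annuli, each made of three squares, joining the loops $a$ and $b$ to the loop $y^3$. The result has $18$ squares and fundamental group $\Lambda$. The link of each new vertex is $K_{2,5}$. The link of the original vertex is obtained from $K_{4,4}$ by adding paths of length two, each joining two vertices in the same part. All links are simple bipartite graphs, so the complex is non-positively curved \cite[Chapter~II.5]{BH}.

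Next, define $\psi\colon\Lambda\to\Lambda$ by $\psi|_\Gamma=\varphi$, $\psi(s)=t$ and $\psi(t)=s$. This respects the two new relations because $tb^3\bar t=sa^3\bar s=y^9$. The image of $\psi$ contains $s$, $t$ and $y^3$, so it contains $a=\bar sy^3s$ and $b=\bar ty^3t$. By Proposition~\ref{prop.frob} it contains $\Gamma$. Thus $\psi$ is surjective.

Finally, set $\alpha=\bar sys$ and $\beta=\bar tyt$, so that $\psi(\alpha)=b$ and $\psi(\beta)=a$. Let
\[w=(\beta y\beta)^{-1}(\alpha x\beta)\qquad\text{and}\qquad c=wy\bar w\bar y.\]
By \eqref{eq.y2} we have $\psi(w)=y^2$, and so $\psi(c)=1$. Now write $c$ out in the generators. Whenever two consecutive stable letters are mutually inverse, the element of $\Gamma$ between them is $y^{\pm1}$. This lies in none of $\langle a\rangle$, $\langle b\rangle$ and $\langle y^3\rangle$. By Britton's Lemma $c\neq1$.
\end{proof}

We keep the notation $\psi$ and $c$ for the rest of the paper. Note that $\Lambda$ is torsion-free and has a finite aspherical $2$-complex.

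\subsection{The Hopf property for lattices}\label{sec.hopfian}
The following proposition is not needed for Theorem~\ref{thm.A}.

\begin{prop}\label{prop.hopfian}
Let $\calt_1$ and $\calt_2$ be as in Section~\ref{sec.pre.lat}. Every torsion-free uniform lattice $\Delta<\Aut(\calt_1)\times\Aut(\calt_2)$ is Hopfian.
\end{prop}
\begin{proof}
Let $\theta\colon\Delta\to\Delta$ be surjective and let $V_j$ be the stabiliser of a vertex of $\calt_j$. By Theorem~\ref{thm.structure} each $V_j$ is commensurated and free of finite rank. Since $\Delta$ acts freely and cocompactly on the product, $V_1$ meets each conjugate of $V_2$ trivially and $V_1\backslash\Delta/V_2$ is finite.

First, $\theta(V_i)\neq1$. Otherwise $\theta$ kills every vertex stabiliser of $\calt_i$, as $\Delta$ is torsion-free. Then $\theta$ factors through a free quotient $\Phi$ of finite rank. The composite $\Phi\twoheadrightarrow\Delta\twoheadrightarrow\Phi$ is injective, so $\Delta$ is free. This is absurd because $\Delta$ is one-ended.

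Let $G_j$ be the closure of the image of $\Delta$ in $\Aut(\calt_j)$. It is unimodular and cocompact, so its action on $\calt_j$ is non-elementary. Apply Theorem~\ref{thm.MS} to the action of $\Delta$ on $\calt_j$ through $\theta$. Since $V_i$ is precompact in $G_i$, there is an $i(j)$ such that $\theta(V_{i(j)})$ has finite orbits on $\calt_j$. Thus $\theta(V_{i(j)})\cap V_j$ has finite index in $\theta(V_{i(j)})$. This intersection is a non-trivial, finitely generated, commensurated subgroup of the free group $V_j$. By Greenberg's theorem (see \cite{KS}) such a subgroup has finite index. So $\theta$ permutes the commensurability classes of $V_1$ and $V_2$. Replacing $\theta$ by $\theta^2$, we may assume it fixes both.

The groups $\theta^n(V_j)$ are torsion-free and virtually free, hence free, and their ranks do not increase with $n$. So for large $n$ the map $\theta$ is injective on $U_j=\theta^n(V_j)$ for $j=1,2$. Suppose $u_1gu_2$ and $u_1'gu_2'$ lie in $\Ker\theta$, with $u_j,u_j'\in U_j$. Then $\theta(\bar u_1'u_1)$ lies in both $\theta(U_1)$ and a conjugate of $\theta(U_2)$, so it is trivial. It follows that $u_1=u_1'$, and then that $u_2=u_2'$. Hence $\Ker\theta$ meets each of the finitely many double cosets $U_1gU_2$ at most once. It is therefore finite, and so trivial.
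\end{proof}

\section{Absorbing direct factors}\label{sec.absorb}

In this section we use the kernel of $\psi$ to generate additional direct factors.

\begin{defn}
A finitely generated group $A$ is \emph{absorbable} if it is normally generated by the elements $\rho(c)$, where $\rho$ ranges over the homomorphisms $\Lambda\to A$.
\end{defn}

A finite free product of absorbable groups is absorbable. So is any finitely generated group which is normally generated by the image of an absorbable group.

\begin{lemma}\label{lem.absorb}
If $A$ is absorbable, then there is a group $M=\Lambda*\dots*\Lambda*\Phi$, with at least one factor $\Lambda$ and with $\Phi$ free of finite rank, which surjects onto $M\times A$.
\end{lemma}
\begin{proof}
Since $A$ is finitely generated, finitely many elements $\rho_1(c),\dots,\rho_k(c)$ normally generate it, where $k\geq1$. Let $M$ have $k$ factors $\Lambda$. The maps $\rho_i$ and a surjection $\Phi\to A$ define a surjection $\rho\colon M\to A$. Let $\Psi=\psi*\dots*\psi*\mathrm{id}$, which is a surjection $M\to M$. The subgroup $\rho(\Ker\Psi)$ is normal in $A$ and contains each $\rho_i(c)$, so it equals $A$. Hence $(\Psi,\rho)\colon M\to M\times A$ is surjective.
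\end{proof}

\begin{lemma}\label{lem.Q}
There is a non-trivial absorbable group $Q$ which is the fundamental group of a finite aspherical $2$-complex.
\end{lemma}
\begin{proof}
By \cite{BM} there is a torsion-free simple uniform lattice $S$ in a product of two trees. It has a finite aspherical $2$-complex, and its vertex lattices contain free groups of every finite rank.

Let $\Lambda'$ be a second copy of $\Lambda$, and let $c'\in\Lambda'$ correspond to $c$. Let $g_1,\dots,g_6$ be the generators of $\Lambda$ and choose distinct non-trivial $h_1,\dots,h_6\in\Lambda'$. The kernel of $\Lambda*\Lambda'\to\Lambda'$ is the free product of the groups $h\Lambda h^{-1}$ with $h\in\Lambda'$. So $c$ and the elements $h_ig_ih_i^{-1}$ generate a free group $H$ of rank seven. Define $H'$ by exchanging the roles of $\Lambda$ and $\Lambda'$. Embed $H$ and $H'$ in two copies $S$ and $S'$ of the lattice, and set
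\[Q=S*_H(\Lambda*\Lambda')*_{H'}S'.\]
The edge groups are free of finite rank, so $Q$ has a finite aspherical $2$-complex. The normal closure of $c$ meets $S$ non-trivially. It therefore contains $S$, hence $H$, and hence $\Lambda$. Likewise the normal closure of $c'$ contains $S'$ and $\Lambda'$.
\end{proof}

\section{Filling facets}\label{sec.fill}

In Section~\ref{sec.fill.def} we define fillings and prove that they are aspherical. In Section~\ref{sec.fill.gen} we find generators for their fundamental groups. In Section~\ref{sec.flip} we give a way to enlarge the fundamental groups of the facets.

\subsection{Plugs and fillings}\label{sec.fill.def}

\begin{defn}
A \emph{plug} is a compact connected manifold with non-empty boundary whose double is aspherical.
\end{defn}

The interval and the one-holed torus are plugs. We write $\Sigma U$ for the suspension of a non-empty space $U$. Its fundamental group is free. So if $\Sigma U$ is aspherical, then it is homotopy equivalent to a (possibly trivial) wedge of circles.

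\begin{lemma}\label{lem.join}
If $Y$ and $B$ are plugs, then $\partial(Y\times B)$ is aspherical.
\end{lemma}
\begin{proof}
A plug is a retract of its double, so the universal covers $\widetilde Y$ and $\widetilde B$ are contractible. Let $U=\partial\widetilde Y$ and $V=\partial\widetilde B$. The double of $\widetilde Y$ covers the double of $Y$ and is homotopy equivalent to $\Sigma U$. Thus $\Sigma U$ is homotopy equivalent to a wedge of circles, and similarly so is $\Sigma V$. Now $\partial(Y\times B)$ is covered by $(\widetilde Y\times V)\cup(U\times\widetilde B)$, which is homotopy equivalent to the join $U*V\simeq(\Sigma U)\wedge V$. Up to homotopy this is a wedge of copies of $\Sigma V$, and hence a wedge of circles.
\end{proof}

\begin{construction}\label{con.fill}
Let $X$ be a manifold with facets $(F_i)_{i\in I}$. For each $i$ choose a plug $B_i$, a homeomorphism $\sigma_i$ of $B_i$ fixing $\partial B_i$ pointwise, and a map $\chi_i\colon F_i\to S^1$. Let $E_i\to F_i$ be the pullback under $\chi_i$ of the mapping torus of $\sigma_i$. It is a bundle with fibre $B_i$ and it contains $F_i\times\partial B_i$. Set
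\[X_i=(X\times\partial B_i)\cup_{F_i\times\partial B_i}E_i.\]
The \emph{filling} $Z$ is the fibre product of the maps $X_i\to X$. It is \emph{untwisted} if every $\chi_i$ is constant. Choosing a point in each $\partial B_i$ gives a section of $Z\to X$.
\end{construction}

Consider a chart $\RR^{n-k}\times[0,\infty)^k$ meeting the facets indexed by $J\subseteq I$. Over it, $Z$ is the product of $\RR^{n-k}$, the manifolds $B_i\cup(\partial B_i\times[0,\infty))$ for $i\in J$, and the manifolds $\partial B_i$ for $i\notin J$. Hence $Z$ is a closed manifold and
\begin{equation}\label{eq.dim}
\dim Z=\dim X+\sum_i(\dim B_i-1).
\end{equation}
The untwisted filling in which every plug is $[0,1]$ is $D(X)$.

We may also leave one facet $F_j$ \emph{unfilled}, by omitting $X_j$ from the fibre product and its term from \eqref{eq.dim}. This gives a compact manifold $Y$ whose boundary is the preimage of $F_j$. Filling $F_j$ as well, with plug $B_j$ and with $\chi_j$ constant, gives $\partial(Y\times B_j)$. For $B_j=[0,1]$ this is the double of $Y$.

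\begin{prop}\label{prop.aspherical}
If $X$ is reflective, then every filling of $X$ is aspherical. If one facet is left unfilled, then the result is a plug.
\end{prop}
\begin{proof}
The second statement follows from the first by filling the remaining facet with $[0,1]$.

We first treat untwisted fillings. Start from $D(X)$ and replace the intervals by the plugs $B_i$ one at a time. At each step we pass from the double of some $Y$ to $\partial(Y\times B_i)$. By induction the double is aspherical, so $Y$ is a plug. Lemma~\ref{lem.join} completes the step.

Now let $Z$ be any filling and let $Z_0$ be the untwisted filling with the same plugs. Both $X$ and $(X\times\{0,1\})\cup(F_i\times[0,1])$ are retracts of $D(X)$, so both are aspherical. Let $\widetilde F_i$ be the full preimage of $F_i$ in the contractible space $\widetilde X$. The second retract has a cover homotopy equivalent to $\Sigma\widetilde F_i$, so
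\[H_1(\widetilde F_i)=H_2(\Sigma\widetilde F_i)=0.\]
It follows that the composite $\widetilde F_i\to F_i\to S^1$ lifts to $\RR$. A lift identifies the pullback of $E_i$ with $\widetilde F_i\times B_i$, by a map which is the identity on $\widetilde F_i\times\partial B_i$. Doing this for each $i$ gives a homeomorphism
\[Z\times_X\widetilde X\cong Z_0\times_X\widetilde X.\]
The right-hand side is a cover of $Z_0$, and it is connected because $Z_0\to X$ has a section. So it is aspherical. The left-hand side covers $Z$, and hence $Z$ is aspherical.
\end{proof}

\subsection{Fundamental groups}\label{sec.fill.gen}
Let $Z$ be a filling of $X$, possibly with one facet unfilled, and suppose that every $\partial B_i$ is connected. We use the section to regard $\pi_1X$ as a subgroup of $\pi_1Z$. For each component $C$ of a filled facet $F_i$, choose a point $x_C\in C$ and any path in $X$ from the basepoint to $x_C$. The path determines a homomorphism $\pi_1(C,x_C)\to\pi_1X$. Together with the copy of $B_i$ over $x_C$, it also determines a homomorphism $\iota_C\colon\pi_1B_i\to\pi_1Z$. Denote the image of $\iota_C$ by $A_C$.

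\begin{lemma}\label{lem.generate}
The following hold:
\begin{enumerate}
\item $\pi_1Z$ is generated by $\pi_1X$ and the subgroups $A_C$;\label{gen.1}
\item if $\chi_i$ is constant, then $A_C$ commutes with the image of $\pi_1(C,x_C)$;\label{gen.2}
\item if $\chi_i|_C$ is surjective on fundamental groups, then for each $g\in\pi_1B_i$ the elements $\iota_C(g)$ and $\iota_C(\sigma_{i*}g)$ are conjugate by an element of $\pi_1X$.\label{gen.3}
\end{enumerate}
\end{lemma}
\begin{proof}
For \eqref{gen.1} we fill the facets one at a time. Let $Y\to X$ be the space obtained so far. It is compact with connected fibres, so the preimage $Y_C$ of each component $C$ of $F_i$ is connected. Filling $F_i$ replaces $Y$ by $Y\times\partial B_i$ and attaches, for each $C$, a $B_i$-bundle over $Y_C$ along the connected subspace $Y_C\times\partial B_i$. This subspace contains a section of the bundle. By van Kampen's theorem, the new fundamental group is generated by $\pi_1Y$, by $\pi_1\partial B_i$, and by one fibre group for each $C$. The image of $\pi_1\partial B_i$ lies in each of these fibre groups, which proves \eqref{gen.1}.

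The sections in the other coordinates embed $E_i$ in $Z$. In case \eqref{gen.2} its restriction to $C$ is $C\times B_i$. In case \eqref{gen.3} its pullback to a loop on which $\chi_i$ has degree one is the mapping torus of $\sigma_i$. Both statements follow.
\end{proof}

\subsection{Flips}\label{sec.flip}
Let $N$ be an $n$-manifold with facets $F,F_1,\dots,F_m$. By analogy with the flip manifolds of Kapovich and Leeb \cite{KL}, the \emph{flip of $N$ along $F$} is
\[X=(N\times F)\cup(F\times N)\subset N\times N.\]
Its facets are the $2m$ sets $X\cap(F_i\times N)$ and $X\cap(N\times F_i)$. Note that
\begin{equation}\label{eq.facet}
X\cap(F_i\times N)=(F_i\times F)\cup\big((F_i\cap F)\times N\big).
\end{equation}

\begin{lemma}\label{lem.flip}
The flip $X$ is a $(2n-1)$-manifold with facets. If $N$ is reflective, then so is $X$.
\end{lemma}
\begin{proof}
The space $X$ is connected because $N$ is. Away from $F\times F$ it is locally $N\times F$ or $F\times N$. Near a point of $F\times F$, let $u,u'\geq0$ be the coordinates normal to $F$ in the two factors. Then $X$ is cut out by $uu'=0$, which replaces these two coordinates by a copy of $\RR$. This proves the first statement.

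Let $Y$ be obtained from $N$ by filling $F_1,\dots,F_m$ with intervals and leaving $F$ unfilled. Its double is $D(N)$, so $Y$ is a plug. By definition $D(X)$ is the preimage of $X$ under $Y\times Y\to N\times N$, which is $\partial(Y\times Y)$. Now apply Lemma~\ref{lem.join}.
\end{proof}

\section{A non-Hopfian aspherical manifold}\label{sec.manifold}

In Section~\ref{sec.plug} we use a twisted filling to construct a plug with absorbable fundamental group. In Section~\ref{sec.proofA} we use that plug in an untwisted filling to prove Theorem~\ref{thm.A}.

\subsection{An absorbable plug}\label{sec.plug}

\begin{prop}\label{prop.plug}
There is a $22$-dimensional plug $B$ with connected boundary such that $\pi_1B$ is absorbable.
\end{prop}
\begin{proof}
Let $Q$ be as in Lemma~\ref{lem.Q} and let $N$ be a thickening of its aspherical $2$-complex. Choose a solid torus $S^1\times D^2\subset\partial N$ whose core is non-trivial in $Q$. The core has infinite order because $Q$ is torsion-free.

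Identify $D^2$ with the union of the top face and the four side faces of a cube. Taking products with $S^1$ divides the solid torus into a top facet $F$ and side facets $P_1,\dots,P_4$. Let $R$ be the closure of the rest of $\partial N$, and note that $R\cap F=\emptyset$. This makes $N$ a manifold with facets, modelled near the solid torus on $S^1\times[0,1]^3$. In $\widetilde N$ the solid torus lifts to disjoint copies of $\RR\times D^2$. Pairwise intersecting faces of a cube meet in a face, so (F) holds for the lifted facets over $F,P_1,\dots,P_4$. Subdivide $R$ into $R_0,\dots,R_3$. By Lemma~\ref{lem.subdivide} and Theorem~\ref{thm.davis}, $N$ is now reflective.

Let $X$ be the flip of $N$ along $F$. It is a reflective $7$-manifold with $16$ facets. Since $F\times F$ is connected, $\pi_1X$ is generated by the images of $Q\times\pi_1F$ and $\pi_1F\times Q$. Each factor $\pi_1F$ maps into the copy of $Q$ on the other side. So $\pi_1X$ is a quotient of $Q*Q$, and is absorbable.

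\smallskip
\noindent\textbf{Claim:} \emph{Every component of every facet of $X$ admits a map to $S^1$ which is surjective on fundamental groups.}

\smallskip
\noindent\textbf{Proof of claim:} By symmetry it suffices to consider the facets in \eqref{eq.facet}. As $R_q\cap F=\emptyset$, the components of $X\cap(R_q\times N)$ are the sets $C_\tau\times F$. We project these to $F$ and then to $S^1$. The facet $X\cap(P_j\times N)$ is connected and contains $P_j\times F$. We project it to $P_j$ and then to $S^1$. This proves the claim.

\smallskip
Let $T$ be a one-holed torus, with $\pi_1T=\langle u,v\rangle$ based on the boundary. A product of two Dehn twists gives a homeomorphism $\sigma$ of $T$ which fixes $\partial T$ pointwise and satisfies
\[\sigma_*(u)=uv,\qquad\sigma_*(v)=vuv.\]
Leave the connected facet $X\cap(P_1\times N)$ unfilled. Fill the other $15$ facets using $T$, $\sigma$ and the maps from the claim. By Proposition~\ref{prop.aspherical} the result $B$ is a plug, and $\dim B=7+15=22$. Its boundary maps onto the unfilled facet with connected fibres, so it is connected.

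Consider the quotient of $\pi_1B$ by the normal closure of $\pi_1X$. By Lemma~\ref{lem.generate}\eqref{gen.3}, the images of $u$ and $v$ under each $\iota_C$ satisfy $u=uv$ and $v=vuv$ there, so they are trivial. By Lemma~\ref{lem.generate}\eqref{gen.1} the quotient is trivial. Hence $\pi_1B$ is absorbable.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.A}}\label{sec.proofA}
Let $B$ be as in Proposition~\ref{prop.plug} and let $A$ be the free product of $14$ copies of $\pi_1B$. Here $14$ is the number of non-empty proper faces of a tetrahedron. By Lemma~\ref{lem.absorb} there is a free product $M$ of copies of $\Lambda$ and $\mathbb Z$ with a surjection
\begin{equation}\label{eq.absorb}
M\twoheadrightarrow M\times A.
\end{equation}
Let $N$ be a thickening of a finite aspherical $2$-complex for $M$. Subdivide $R=\partial N$ into facets $R_0,\dots,R_3$. By Lemma~\ref{lem.subdivide} and Theorem~\ref{thm.davis}, $N$ is reflective. Let $X$ be the flip of $N$ along $R_3$. It is a reflective $7$-manifold with six facets. Let $Z$ be the untwisted filling of $X$ in which every plug is $B$. By Proposition~\ref{prop.aspherical} and \eqref{eq.dim}, $Z$ is a closed aspherical manifold of dimension $7+6\cdot21=133$.

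We first compute $\pi_1X$. The facet $R_3$ is the disjoint union of the contractible cells $C_\tau$, where $\tau$ ranges over the tetrahedra of $\partial N$. So $X$ is a finite graph of spaces with vertex spaces $C_\tau\times N$ and $N\times C_\tau$, and with contractible edge spaces $C_\tau\times C_{\tau'}$. Therefore
\[\pi_1X=M_1*\dots*M_k*\Phi,\]
where $\Phi$ is free of finite rank and the $M_\ell\cong M$ are the fundamental groups of the vertex spaces. We fix basepoints in the vertex spaces, and paths to them from the basepoint of $X$, which realise this decomposition. By Theorem~\ref{thm.B} we have $\pi_1X\cong\pi_1K$, where $K$ is a non-positively curved wedge of circles and copies of the $18$-square complex.

The projection $Z\to X$ has a section, so it induces a surjection $\pi_1Z\to\pi_1X$. We now construct a surjection in the other direction.

Every simplex $\upsilon$ of $\partial N$ with $\dim\upsilon\leq2$ is a face of a tetrahedron, so $C_\upsilon$ meets $R_3$. As in \eqref{eq.facet}, it follows that the sets $X\cap(C_\upsilon\times N)$ and $X\cap(N\times C_\upsilon)$ are connected. They are therefore the components of the facets of $X$.

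Let $C=X\cap(C_\upsilon\times N)$. Choose a tetrahedron $\tau$ containing $\upsilon$ and \emph{assign} $C$ to the vertex space $C_\tau\times N$. Let $M_\ell$ be the group of this vertex space and let $(p,q)$ be its basepoint. Pick $z\in C_\upsilon\cap C_\tau$ and set $x_C=(z,q)$. Join the basepoint of $X$ to $x_C$ by the fixed path to $(p,q)$, followed by a path in $C_\tau\times\{q\}$. The component $C$ contains $\{z\}\times N$, so the image of $\pi_1(C,x_C)$ contains $M_\ell$. By Lemma~\ref{lem.generate}\eqref{gen.2}, the group $A_C$ commutes with $M_\ell$. We treat the components $X\cap(N\times C_\upsilon)$ symmetrically.

Let $G_\ell\leq\pi_1Z$ be generated by $M_\ell$ and the groups $A_C$ for those $C$ assigned to its vertex space. At most $14$ components are assigned to each vertex space. So $G_\ell$ is a quotient of $M\times A$, and by \eqref{eq.absorb} there is a surjection $M_\ell\to G_\ell$. These surjections and the inclusion of $\Phi$ define a homomorphism
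\[\pi_1X=M_1*\dots*M_k*\Phi\longrightarrow\pi_1Z.\]
Its image contains $\pi_1X$ and every $A_C$, so it is surjective by Lemma~\ref{lem.generate}\eqref{gen.1}. Thus each of $\pi_1Z$ and $\pi_1K$ is a quotient of the other.

Finally, $\Lambda$ is a free factor of $\pi_1X$. So $\psi$ extends to a surjective endomorphism $\Psi$ of $\pi_1X$ which is not injective. The composite of surjections
\[\pi_1Z\longrightarrow\pi_1X\overset{\Psi}{\longrightarrow}\pi_1X\longrightarrow\pi_1Z\]
is then not injective, so $\pi_1Z$ is non-Hopfian. Products of $Z$ with tori give examples in all higher dimensions.\qed

\begin{remark}
Sections~\ref{sec.absorb}--\ref{sec.manifold} use the curvature of $\Lambda$ only to obtain $K$. For \ref{q1} alone, $\Lambda$ can be replaced by any non-Hopfian group with a finite aspherical $2$-complex, such as $\mathrm{BS}(2,3)$. The full statement of Theorem~\ref{thm.A} does require a negative answer to \ref{q2}. Indeed, if $\pi_1K$ were Hopfian then it would be isomorphic to $\pi_1Z$, which has cohomological dimension $133$.
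\end{remark}

\section{Some questions}\label{sec.questions}

Our endomorphism of $\pi_1Z$ factors through a group of cohomological dimension two, so the corresponding self-map has degree zero.

\begin{question}
Can a self-map of non-zero degree of a closed orientable aspherical manifold be surjective, but not injective, on fundamental groups?
\end{question}

The twisted filling in Proposition~\ref{prop.plug} gives no control on curvature.

\begin{question}
Is there a closed locally $\CAT(0)$ manifold with non-Hopfian fundamental group? Can it be a non-positively curved cube complex?
\end{question}

We have made little effort to minimise the dimension.

\begin{question}
Is there a closed aspherical $4$-manifold with non-Hopfian fundamental group?
\end{question}

\end{document}
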